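\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Parabolic Harnack inequality with integrable degeneracy]{A Harnack inequality for parabolic equations in non-divergence form with integrable degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Harnack inequality for $u_t=\tr(a(x,t)D^2u)$ in $n$ space dimensions when the measurable matrix $a$ is bounded neither from above nor from below. The only assumption is that $(1+\tr a)^{n+1}/\det a$ belongs to $L^q$ for some $q>n+2$. For $n\ge4$ the inequality fails for every $q<n+2$, and the power of the $L^q$ norm in our bound is optimal. If $\lambda(x,t)I\le a\le I$, it suffices that $\lambda^{-1}\in L^p$ with $p>n^2+n-1$. The proof uses a stack of cylinders whose sizes and shapes depend on the level of the solution.
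\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the statement of the main results}

We study nonnegative solutions of
\begin{equation}\label{eq}
u_t=a(x,t):D^2u\qquad\text{in }Q=B_{10}\times(-12,0)\subset\R^n\times\R .
\end{equation}
Here $a:M=\tr(aM)$, and the matrix $a$ is measurable, symmetric and positive definite almost everywhere. No pointwise bound is imposed on its eigenvalues. We measure the degeneracy of the equation by
\begin{equation}\label{w}
w=\frac{(1+\tr a)^{n+1}}{\det a}\ \ge 1 .
\end{equation}
This function is bounded exactly when \eqref{eq} is uniformly parabolic, and then the Harnack inequality is the theorem of Krylov and Safonov \cite{KS}. We ask whether integrability of $w$ can replace boundedness, and how much of it is needed.

Solutions are understood in the strong sense, as specified in Section \ref{s:n}. We write $Q^-=B_1\times(-11,-10)$.

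\begin{rmrk}
We call a constant universal if it is determined by $n$ and by the exponents in the hypotheses. The letters $C$ and $c$ stand for positive universal constants. In particular they do not depend on any norm of $a$.
\end{rmrk}

\subsection*{Statement of the main results}

\begin{thrm}\label{main}
Let $w\in L^q(Q)$ with $n+2<q<\infty$. Then every nonnegative solution of \eqref{eq} satisfies
\begin{equation}\label{harnack}
\sup_{Q^-}u\le\exp\Big(C\|w\|_{L^q(Q)}^{\frac{q}{q-n-2}}\Big)\,u(0,0).
\end{equation}
\end{thrm}

Both exponents in this statement are optimal when $n\ge4$.

\begin{thrm}\label{sharp}
Let $n\ge4$. For every large $j$ there are a smooth positive definite matrix field $a\le CI$ on $\overline Q$ and a nonnegative solution $u$ of \eqref{eq} such that
\[
|\{a\ne I\}|\le Cj^{-n-2},\qquad w\le Cj(\log j)^2,\qquad \sup_{Q^-}u\ge e^{j}u(0,0)>0 .
\]
Hence for $q<n+2$ there is no Harnack inequality with a constant controlled by $\|w\|_{L^q(Q)}$, and for $q>n+2$ the power $q/(q-n-2)$ in \eqref{harnack} cannot be lowered.

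For $n=2,3$ there are such examples with $|\{a\neq I\}|\le Cj^{-n-1}$ and $w\le Cj$, so the inequality fails for $q<n+1$.
\end{thrm}

If $\lambda(x,t)I\le a\le I$, then $w\le C\lambda^{-n}$, and Theorem \ref{main} applies when $\lambda^{-1}\in L^p$ with $p>n^2+2n$. We obtain a larger range by letting the shape of the cylinders change with the level.

\begin{thrm}\label{lam}
Let $\lambda(x,t)I\le a\le I$, where $\lambda>0$ and $\lambda^{-1}\in L^p(Q)$ with $n^2+n-1<p<\infty$. Then every nonnegative solution of \eqref{eq} satisfies $\sup_{Q^-}u\le H\,u(0,0)$, where $H$ depends only on $n$, $p$ and $\|\lambda^{-1}\|_{L^p(Q)}$.
\end{thrm}

For supersolutions there is an estimate on the logarithmic scale, valid down to $q=1$.

\begin{thrm}\label{weak}
Let $w\in L^q(Q)$ with $1\le q<\infty$, and let $u\ge0$ be a supersolution of \eqref{eq} with $u(0,0)\le1$. Then
\[
|\{u>e^k\}\cap Q^-|\le C\,\|w\|_{L^q(Q)}^q\,k^{-q}\qquad\text{for all }k>0 .
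\]
\end{thrm}

\begin{rmrk}
The particular cylinders play no role, since the usual chain of rescaled copies gives the inequality between any two compact sets separated in time. On the parabolic dilation of $Q$ by a factor $R$, the constant in \eqref{harnack} depends only on the mean of $w^q$. So if $a$ is a stationary ergodic random field in space-time with $\mathbb E\,w^q<\infty$ and $q>n+2$, then almost surely the Harnack inequality holds for all large $R$ with a deterministic constant.
\end{rmrk}

\begin{rmrk}
We do not decide the endpoint $q=n+2$, the optimal value of $q$ for $n\le3$, or whether the exponent in Theorem \ref{lam} is optimal.
\end{rmrk}

We now place these results among earlier ones. In divergence form, Harnack inequalities under integrability assumptions are classical. See Trudinger \cite{Tr} and Bella and Sch\"affner \cite{BS} for elliptic equations, and Kruzhkov and Kolodii \cite{KK} for parabolic ones. In non-divergence form, Armstrong and Smart \cite{AS} proved decay of oscillation for elliptic equations when $\lambda^{-1}\in L^n$, and applied it to homogenization. The closest work known to us is a preprint of Bowman \cite{Bo}, which we describe from memory. It proves the elliptic Harnack inequality for $\lambda^{-1}\in L^p$ with $p$ large, by combining a logarithmic weak Harnack inequality with a logarithmic local maximum principle. Our proof has the same two halves.

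The parabolic results that we know use more than an integral bound. Cho, Fang and Phan \cite{CFP} treat a uniformly elliptic matrix multiplied by a scalar Muckenhoupt weight of small mean oscillation, which is a condition at every scale. For balanced random walks, Deuschel and Guo \cite{DG} assume uniform ellipticity, and Berger and Criens \cite{BC} assume a static i.i.d.\ environment. To our knowledge, a Harnack inequality for \eqref{eq} with a constant depending only on $\|w\|_{L^q}$ or on $\|\lambda^{-1}\|_{L^p}$ was not known for any finite exponent.

\medskip

Our starting point is an idea of Arya \cite{A}, who studied uniformly parabolic equations with a superlinear gradient term. There the basic measure estimate at a given level is valid only on cubes below a size determined by that level. Arya fits the stack of cubes to this sequence of sizes, and lets the region under study shrink by summable amounts as the level rises. Equation \eqref{eq} is linear, but it has no scale invariance either, because the mean of $w$ can be very large on small cylinders. We therefore attach a geometry to each level. At the level where the superlevel set has measure at most $m$, we work with cylinders of radius $r$ and height $m^{-\tau}r^2$. We take $\tau=0$ for Theorem \ref{main} and $\tau>0$ for Theorem \ref{lam}. The radii are read off from $m$ in the supersolution estimate, and from the integral of the weight over the level set in the subsolution estimate. The radii of the second kind are summable when $q>n+2$.

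There is a second obstacle. The classical proof uses a barrier to place the contact set inside a prescribed cube, and that barrier needs pointwise ellipticity. We replace it by a parabolic version of Mooney's argument \cite{Mo}, in which steeper paraboloids tangent to an envelope produce new contact points. In the parabolic case the new points appear after a time lag, and the level-dependent cylinders control this lag. The method of sliding paraboloids is due to Savin \cite{Sa}, and to Y.~Wang \cite{Wa} in the parabolic setting. The Jacobian computation behind it goes back to Krylov \cite{Kr} and Tso \cite{Ts}.

\medskip

Other uses of level-dependent geometry in non-divergence form can be found in the papers of Arya and Julin \cite{AJ1,AJ2}. In those papers the ratio of the ellipticity constants is bounded.

Section \ref{s:n} contains the notation, the tools and the example that proves Theorem \ref{sharp}. Theorems \ref{main}, \ref{lam} and \ref{weak} are proved in Section \ref{s:m}. Two computations, Lemmas \ref{area} and \ref{barriers}, are left to the Appendix.

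\section{Notations and Preliminaries}\label{s:n}

Points of $\R^{n+1}$ are written $z=(x,t)$, and $|E|$ is the Lebesgue measure of $E$. The symbols $D$ and $D^2$ refer to the space variables.

\begin{dfn}
Let $U$ be an open cylinder. A function $u\in C(\overline U)\cap W^{2,1}_{n+1,\mathrm{loc}}(U)$ is a supersolution in $U$ if $u_t\ge a:D^2u$ almost everywhere. It is a subsolution if $-u$ is a supersolution, and a solution if it is both.
\end{dfn}

For $\alpha,\beta,\theta>0$ we put
\[
P^{\alpha,\beta}_{y,s}(x,t)=\beta(t-s)-\frac\alpha2|x-y|^2,\qquad
w_\theta=\frac{(\theta^{-1}+\tr a)^{n+1}}{\det a},
\]
so that $w_1=w$. We say that $P$ \emph{touches $u$ from below} at $z_1=(x_1,t_1)\in\overline U$ if $P(z_1)=u(z_1)$ and $P\le u$ on $\overline U\cap\{t\le t_1\}$. The following form of the Krylov--Tso estimate is proved in the Appendix.

\begin{lemma}\label{area}
Let $v$ be a supersolution in a cylinder $U\subset Q$, let $\theta=\alpha/\beta$, and let $Z\subset\R^{n+1}$ be compact. Suppose that for each $(y,s)\in Z$ the paraboloid $P^{\alpha,\beta}_{y,s}$ is strictly below $v$ on the bottom of $\overline U$ and strictly above $v$ at some point of $\overline U$. Let $\cC$ be the set of all points where one of these paraboloids touches $v$ from below. If $\cC\subset U$, then
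\[
|Z|\le\theta\int_{\cC}w_\theta .
\]
\end{lemma}

We use a variant of the monotone envelope of \cite{IS}.

\begin{dfn}\label{envdef}
Let $0\le u\in C(\overline Q)$. We denote by $\Gamma=\Gamma_{\alpha,\beta}$ the largest function on $\R^n\times[-12,0]$ such that
\begin{itemize}
\item[(a)] $\Gamma+\frac\alpha2|x|^2$ is convex in $x$, and $\Gamma-\beta t$ is nonincreasing in $t$;
\item[(b)] $\Gamma\le u$ on $\overline Q$, and $\Gamma(\cdot,-12)\le0$.
\end{itemize}
The contact set is $A(\alpha,\beta)=\{z\in\overline Q: u(z)=\Gamma_{\alpha,\beta}(z)\}$.
\end{dfn}

\begin{lemma}\label{env}
The envelope exists, is continuous, and satisfies $0\le\Gamma\le\beta(t+12)$. The set $A(\alpha,\beta)$ increases with $\alpha$ and with $\beta$, and $u\le12\beta$ on it. It contains every point at which some $P^{\alpha,\beta}_{y,s}$ with $s\ge-12$ touches $u$ from below.
\end{lemma}

\begin{proof}
Set
\[
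\Phi(y,t)=\min\Big\{\beta(t+12),\ \min_{(x,t')\in\overline Q,\ t'\le t}\Big(u(x,t')+\frac\alpha2|x-y|^2+\beta(t-t')\Big)\Big\}.
\]
Then $\Phi$ is continuous, $0\le\Phi\le\beta(t+12)$, and $\Phi-\beta t$ is nonincreasing in $t$. Hence
\[
\Gamma(x,t)=\max_{y\in\R^n}\Big(\Phi(y,t)-\frac\alpha2|x-y|^2\Big)
\]
is continuous, obeys the same bounds, and satisfies (a) and (b).

If $P=P^{\alpha,\beta}_{y,s}$ has $s\ge-12$ and $P\le u$ up to time $t$, then $\beta(t-s)\le\Phi(y,t)$, so $P(\cdot,t)\le\Gamma(\cdot,t)$. This proves the last assertion. It also proves maximality. Indeed, a function $v$ satisfying (a) and (b) is supported at any point $(x,t)$ by a paraboloid $P^{\alpha,\beta}_{y,s}$ that stays below $v$ up to time $t$, and (b) forces $s\ge-12$. Finally, condition (a) becomes weaker as $\alpha$ and $\beta$ grow, so $\Gamma_{\alpha,\beta}$ and the contact set increase.
\end{proof}

The coefficients will enter only through the following condition, in which $K\ge1$, $0\le\sigma\le1$, $0\le\tau\le1/n$ and $\nu:=\sigma+\tau>0$:
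\begin{equation}\label{H}\tag{H}
\int_E w_{m^{-\tau}}\le Km^{1-\sigma}\qquad\text{whenever }E\subset Q\text{ and }|E|\le m\le1 .
\end{equation}

\begin{lemma}\label{check}
\textup{(i)} If $w\in L^q(Q)$ with $1\le q<\infty$, then \eqref{H} holds with $\sigma=1/q$, $\tau=0$ and $K=\|w\|_{L^q(Q)}$.

\textup{(ii)} If $\lambda I\le a\le I$ and $\lambda^{-1}\in L^p(Q)$ with $n\le p<\infty$, then \eqref{H} holds with $\sigma=\frac{n-1}{p}$, $\tau=\frac1{(n+1)p}$ and $K=C\|\lambda^{-1}\|_{L^p(Q)}^n$.
\end{lemma}

\begin{proof}
Part (i) is H\"older's inequality. For (ii), let $\Lambda\le1$ be the largest eigenvalue of $a$. Then $(\tr a)^{n+1}\le C\Lambda$ and $\det a\ge\Lambda\lambda^{n-1}\ge\lambda^n$, so
\[
w_\theta\le C\big(\lambda^{1-n}+\theta^{-n-1}\lambda^{-n}\big).
\]
For $\theta=m^{-\tau}$ we have $\theta^{-n-1}=m^{1/p}$. Since $\|\lambda^{-1}\|_{L^p(Q)}\ge1$, H\"older's inequality bounds the integral of each term over $E$ by $Km^{1-(n-1)/p}$.
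\end{proof}

\subsection*{Example.}
We construct the equations of Theorem \ref{sharp}. They differ from the heat equation only in a thin moving tube. The core of the tube carries large values in from the lateral boundary, and its wall keeps them from leaking out.

Let $n\ge4$ and let $h>0$ be small. With $\gamma=\gamma(n)$ from Lemma \ref{barriers} below, put
\[
k=\frac1{6h^2},\qquad L=\frac{k}{22\gamma},\qquad \mu=\frac{h}{64\log(1/h)} .
\]
We work in $\Omega=B_{10L}\times(-12L^2,0)$ and rescale at the end. Write $x=(x',y)\in\R^{n-2}\times\R^2$ and $\bar t=t+\frac{21}2L^2$, and set
\[
G(x')=e^{x_2}(\cos x_1,\sin x_1),\qquad X=x'-\bar te_1,\qquad Y=y-G(x'),\qquad \varrho=|X|^2+\frac{|Y|^2}{h^2}.
\]
On the tube $\{\varrho\le3\}$ we have $|x_2|\le2$, so the derivatives of $G$ are bounded there. For symmetric matrices $b$ and $e$ of sizes $n-2$ and $2$, define
\[
a[b,e]=\Sigma\begin{pmatrix}b&0\\0&e\end{pmatrix}\Sigma^T,\qquad \Sigma=\begin{pmatrix}I&0\\DG&I\end{pmatrix}.
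\]
The two matrices we need are
\[
a_{\rm core}=a\Big[I+\frac{e^{-2x_2}}{8h}\big(Y_1D^2G_1+Y_2D^2G_2\big),\ \mu I\Big],\qquad
a_{\rm wall}=a\Big[I,\ I-\frac{Y\otimes Y}{|Y|^2+h^4}\Big].
\]
On $\{\varrho\le1\}$, the first argument of $a_{\rm core}$ lies between $\frac12I$ and $2I$. On $\{\varrho\le3\}$ we have $\det a_{\rm wall}\ge h^2/4$.

Let $a$ equal $a_{\rm core}$ for $\varrho\le\frac12$, $a_{\rm wall}$ for $1\le\varrho\le2$, and $I$ for $\varrho\ge3$. In the two remaining regions, interpolate by smooth convex combinations of the two neighbouring matrices. Since $\log\det$ is concave,
\begin{equation}\label{exw}
a\le CI,\qquad w\le C\mu^{-2}\le Ch^{-2}\log^2(1/h).
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$. Write $\cL=a:D^2-\partial_t$.

\begin{lemma}\label{barriers}
There is $\gamma=\gamma(n)>0$ such that the following holds for small $h$.
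\begin{itemize}
\item[(i)] The function
\[
\underline u=e^{-\gamma(\bar t+11L)}\Big(\frac14-|X|^2\Big)_+^2\Big(1-h\,e^{|Y|^2/(16\mu h)}\Big)_+
\]
is positive exactly when $|X|<\frac12$ and $|Y|<\frac h2$, and $\cL\underline u\ge0$ there.
\item[(ii)] The function $\psi=e^{-k(\varrho-1)}\chi(\varrho)$ satisfies $\cL\psi\le Ch^{-6}e^{-k}$ in $\{\varrho>1\}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $n\geq4$. The coefficients are smooth and uniformly parabolic on $\overline\Omega$. Let $u$ solve $\cL u=0$ in $\Omega$ with $u=\underline u$ on the parabolic boundary. On the part of $\overline\Omega$ where $\underline u>0$ we have $\bar t\ge-11L$, so $\underline u\le1$. The maximum principle gives $0\le u\le1$ and $u\ge\underline u$. In particular,
\[
u\ge\tfrac1{32}e^{-11\gamma L}=\tfrac1{32}e^{-k/2}\qquad\text{at the point }x'=0,\ y=(1,0),\ \bar t=0 .
\]
In $\Omega\cap\{\varrho>1\}$ we compare $u$ with $\psi+Ch^{-6}e^{-k}(t+12L^2)$. This is allowed because $\psi=1$ on $\{\varrho=1\}$, and the boundary data vanish where $\varrho\ge1$. Since $\psi(0,0)=0$, we get $u(0,0)\le Ch^{-6}L^2e^{-k}$. Also $u(0,0)>0$ by the strong maximum principle. For small $h$, the ratio of the two values of $u$ is therefore at least $e^j$, where $j=k/3$.

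The tube meets $\Omega$ for a time at most $CL$, and its time slices have measure at most $Ch^2$. So its measure in $\Omega$ is at most $CLh^2\le C$. The map $(x,t)\mapsto(x/L,t/L^2)$ preserves the form of the equation and sends $\Omega$ to $Q$. It sends the point above into $Q^-$, and the tube to a set of measure at most $CL^{-n-2}$. As $j$, $L$ and $h^{-2}$ are comparable, \eqref{exw} gives the stated bounds. They imply
\[
\|w\|_{L^q(Q)}\le C+Cj^{\frac{q-n-2}{q}}(\log j)^2 ,
\]
and both consequences follow by letting $j\to\infty$.

For $n=2,3$, take instead $X=x-\frac12\bar te_1$, $\varrho=|X|^2$, $k=1/(8h^2)$, $L=k/(44\gamma)$, and
\[
a_{\rm core}=I,\qquad a_{\rm wall}=I-\frac{X\otimes X}{|X|^2+h^2},\qquad \underline u=e^{-\gamma(\bar t+22L)}\Big(\frac14-|X|^2\Big)_+^2 .
\]
The two inequalities of Lemma \ref{barriers} remain true, as we check at the end of the Appendix. The same comparison applies, with the lower bound taken at $x=0$, $\bar t=0$. Now $w\le Ch^{-2}$, and the tube has measure at most $CL$ before rescaling.
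\end{proof}

\section{Proof of the Main Theorems}\label{s:m}

We begin with the basic measure estimate. It says that doubling $\alpha$ and $\beta$ creates new contact points, whose weighted measure controls the measure of the non-contact set. Put
\[
R_0=B_2\times(-12,-9),\qquad R_*=B_{3/2}\times\big(-\tfrac{23}2,-\tfrac{19}2\big).
\]

\begin{lemma}\label{layer}
Let $u\ge0$ be a supersolution in $Q$. Write $\theta=\alpha/\beta$, $A=A(\alpha,\beta)$ and $A'=A(2\alpha,2\beta)$.
\begin{itemize}
\item[(i)] If $\alpha=\beta\ge1$ and $u(0,0)\le1$, then
\[
|R_0\setminus A|\le2^{n+1}\int_{A'\setminus A}w .
\]
\item[(ii)] Let $\rho>0$, and let $R'\subset R\subset R_0$ be open cylinders such that
\[
B_{7\rho}(x)\times(t-\theta\rho^2,t+2\theta\rho^2)\subset R\qquad\text{for all }(x,t)\in R'.
\]
Suppose that every cylinder $B_\rho(x)\times(t,t+\theta\rho^2)\subset R$ contains a point where $u\le\alpha\rho^2$. Then
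\[
|R'\setminus A|\le2^{n+1}\theta\int_{R\cap(A'\setminus A)}w_\theta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be a compact subset of $R_0\setminus A$ in case (i), and of $R'\setminus A$ in case (ii). It suffices to bound $|E|$. Write $\Gamma=\Gamma_{\alpha,\beta}$.

\medskip
\textbf{Step 1: The family of paraboloids.} Define
\[
\phi(y,t)=\min_{x\in\R^n}\big(\Gamma(x,t)+\alpha|x-y|^2\big),\qquad S(y,t)=t-\frac{\phi(y,t)}{2\beta}.
\]
The function being minimized is uniformly convex, so it has a unique minimizer $\xi(y,t)$, which is continuous in $(y,t)$. By Lemma \ref{env},
\begin{equation}\label{phib}
\alpha|\xi(y,t)-y|^2\le\phi(y,t)\le\Gamma(y,t)\le\beta(t+12).
\end{equation}
We have $x=\xi(y,t)$ if and only if $2\alpha y$ is a subgradient of $\Gamma(\cdot,t)+\alpha|\cdot|^2$ at $x$. This subdifferential is nonempty everywhere and strongly monotone with constant $\alpha$. Hence $\xi(\cdot,t)$ maps $\R^n$ onto $\R^n$ and is $2$-Lipschitz. Moreover $\phi-\beta t$ is nonincreasing in $t$, so
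\begin{equation}\label{Smon}
S(y,t')-S(y,t)\ge\tfrac12(t'-t)\qquad\text{for }t'>t .
\end{equation}
Consider the compact sets
\[
E'=\{(y,t):(\xi(y,t),t)\in E\},\qquad Z=\{(y,S(y,t)):(y,t)\in E'\}.
\]
Slicing at fixed $t$ gives $|E|\le2^n|E'|$. Slicing at fixed $y$ and using \eqref{Smon} gives $|E'|\le2|Z|$. Thus
\begin{equation}\label{EZ}
|E|\le2^{n+1}|Z| .
\end{equation}

Fix $(y,s)\in Z$, say $s=S(y,t_0)$ with $x_0=\xi(y,t_0)$ and $z_0=(x_0,t_0)\in E$. By \eqref{phib}, $-12\le s\le t_0$. Let
\[
P=P^{2\alpha,2\beta}_{y,s}=2\beta(t-s)-\alpha|x-y|^2 .
\]
Then $\min_x(\Gamma-P)(x,t)=2\beta(s-S(y,t))$. By \eqref{Smon}, $P\le\Gamma$ for $t\le t_0$, with equality only at $z_0$. Since $\Gamma\le u$ and $\Gamma(z_0)<u(z_0)$, we conclude that
\begin{equation}\label{below}
P<u\qquad\text{on }\overline Q\cap\{t\le t_0\}.
\end{equation}
If $P$ touches $u$ from below at $z_1=(x_1,t_1)$, then $t_1>t_0$ by \eqref{below}. Since $u\ge0$, we also have
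\begin{equation}\label{x1}
|x_1-y|^2\le2(t_1-s)/\theta .
\end{equation}

\medskip
\textbf{Step 2: Location of the touching points.} In case (i), \eqref{phib} gives $|x_0-y|^2<3$, so $|y|<4$. Hence
\[
P(0,0)=\alpha(-2s-|y|^2)\ge2\alpha>u(0,0).
\]
Every touching point therefore has $t_1<0$, and $|x_1|<4+\sqrt{24}<10$ by \eqref{x1}. So $z_1\in Q$.

Consider case (ii). If $|x-x_0|\le6\rho$, the cylinder $B_\rho(x)\times(t_0-\theta\rho^2,t_0)$ contains a point $(\hat x,\hat t)$ where $u\le\alpha\rho^2$. Then
\[
\Gamma(\hat x,t_0)\le u(\hat x,\hat t)+\beta(t_0-\hat t)\le2\alpha\rho^2,
\]
and so
\begin{equation}\label{anchor}
\phi(y,t_0)\le2\alpha\rho^2+\alpha\big(|x-y|+\rho\big)^2\qquad\text{whenever }|x-x_0|\le6\rho .
\end{equation}
Let $\ell=|y-x_0|$. If $\ell\ge4\rho$, take $x$ on the segment from $x_0$ to $y$, at distance $4\rho$ from $x_0$. Then \eqref{phib} and \eqref{anchor} give $\ell^2\le2\rho^2+(\ell-3\rho)^2$, that is, $6\ell\le11\rho$. This is a contradiction, so $\ell<4\rho$. We may now take $x=y$ in \eqref{anchor}, which gives $t_0-s\le\frac32\theta\rho^2$.

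The cylinder $B_\rho(y)\times(t_0+\theta\rho^2,t_0+2\theta\rho^2)$ also contains a point where $u\le\alpha\rho^2$. At that point
\[
P>2\beta\theta\rho^2-\alpha\rho^2=\alpha\rho^2\ge u .
\]
Every touching point therefore has $t_0<t_1<t_0+2\theta\rho^2$. By \eqref{x1}, $|x_1-y|^2\le7\rho^2$, so $|x_1-x_0|<7\rho$. Thus $z_1\in R$.

\medskip
\textbf{Step 3: The touching points are new.} Let $\cC$ be the set of all touching points for $(y,s)\in Z$. By \eqref{below} and Step 2, Lemma \ref{area} applies in $Q$ with the parameters $2\alpha$, $2\beta$. It gives $|Z|\le\theta\int_\cC w_\theta$. Lemma \ref{env} gives $\cC\subset A'$. In view of \eqref{EZ}, it remains to show that $|\cC\cap A|=0$.

For almost every $t$ we have $u(\cdot,t)\in W^{2,n+1}_{\rm loc}\subset C^1$. Suppose that $P$ touches $u$ at a point $z_1\in A$ and that $t_1$ is such a time. The $C^1$ function $u(\cdot,t_1)+\alpha|\cdot-y|^2$ has an interior minimum at $x_1$, with value $2\beta(t_1-s)$. The convex function $\Gamma(\cdot,t_1)+\alpha|\cdot-y|^2$ lies below it and agrees with it at $x_1$. Its only subgradient at $x_1$ is therefore $0$, so it is also minimal at $x_1$. Hence $\phi(y,t_1)=2\beta(t_1-s)$, which means that $S(y,t_1)=s=S(y,t_0)$. This contradicts \eqref{Smon}, because $t_1>t_0$.
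\end{proof}

\textbf{The intrinsic cylinders.} From now on we assume \eqref{H}. For $j\ge0$ define $m_j$, $\theta_j$ and $\rho_j$ by
\[
m_j=2^{-j}m_0,\qquad\theta_j=m_j^{-\tau},\qquad|B_{\rho_j}|\,\theta_j\rho_j^2=2m_j .
\]
Then $\rho_j\le Cm_j^{1/(n+2)}$ and $\theta_j\rho_j^2=Cm_j^{(2-n\tau)/(n+2)}$. Since $n\tau\le1$, we can fix a universal $m_0\in(0,1]$ such that
\[
\sum_{j\ge0}\big(7\rho_j+2\theta_j\rho_j^2\big)\le\tfrac12 .
\]
Let $R_{j+1}$ be obtained from $R_j$ by reducing the radius by $7\rho_j$ and removing a time interval of length $2\theta_j\rho_j^2$ from each end. Every $R_j$ contains $R_*$.

The next lemma takes the place of the $L^\epsilon$-estimate.

\begin{lemma}\label{decay}
Assume \eqref{H}, and let $u\ge0$ be a supersolution in $Q$ with $u(0,0)\le1$. There are positive integers $N_0<N_1<\cdots$ such that, for all $j$,
\[
N_j\le CKm_j^{-\nu},\qquad\big|\{u>12\cdot2^{N_j}\}\cap R_*\big|\le m_j .
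\]
\end{lemma}

\begin{proof}
Write $A_N^\theta=A(2^N\theta,2^N)$. By Lemma \ref{env}, these sets increase with $N$ and with $\theta$, and $u\le12\cdot2^N$ on $A_N^\theta$. It is therefore enough to arrange that
\begin{equation}\label{ind}
\big|R_j\setminus A_{N_j}^{\theta_j}\big|\le m_j .
\end{equation}

Splitting $Q$ into sets of measure at most $1$ and using \eqref{H} with $m=1$, we get $\int_Qw\le CK$. Apply Lemma \ref{layer}(i) with $\alpha=\beta=2^N$ for $0\le N<N_0$, and add the results. The sets $A^1_{N+1}\setminus A^1_N$ are disjoint, so
\[
N_0\,\big|R_0\setminus A_{N_0}^1\big|\le CK .
\]
As $\theta_0\ge1$, the choice $N_0=\lceil CK/m_0\rceil$ gives \eqref{ind} for $j=0$.

Suppose that \eqref{ind} holds for some $j$. A cylinder of radius $\rho_j$ and height $\theta_j\rho_j^2$ has measure $2m_j$. If it lies in $R_j$, it must meet $A_{N_j}^{\theta_j}$, so it contains a point where $u\le12\cdot2^{N_j}$. Put
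\[
N'=N_j+\Big\lceil\log_2\frac{12}{\theta_j\rho_j^2}\Big\rceil .
\]
For every $N\ge N'$, Lemma \ref{layer}(ii) then applies with $\alpha=2^N\theta_j$, $\beta=2^N$, $\rho=\rho_j$, $R=R_j$ and $R'=R_{j+1}$. We add the resulting inequalities for $N'\le N<N'+i$. The sets $R_j\cap(A_{N+1}^{\theta_j}\setminus A_N^{\theta_j})$ are disjoint subsets of $R_j\setminus A_{N_j}^{\theta_j}$. So \eqref{ind} and \eqref{H} give
\[
i\,\big|R_{j+1}\setminus A_{N'+i}^{\theta_j}\big|\le2^{n+1}\theta_j\int_{R_j\setminus A_{N_j}^{\theta_j}}w_{\theta_j}\le2^{n+1}Km_j^{1-\nu}.
\]
Take $i=\lceil2^{n+2}Km_j^{-\nu}\rceil$ and $N_{j+1}=N'+i$. Since $\theta_{j+1}\ge\theta_j$, this proves \eqref{ind} for $j+1$.

Finally, $N'-N_j\le C(1+j)\le Cm_j^{-\nu}$. Hence $N_{j+1}-N_j\le CKm_j^{-\nu}$, and summing the geometric series gives the bound on $N_j$.
\end{proof}

We turn to subsolutions.

\begin{lemma}\label{growth}
There is $c_0=c_0(n)>0$ with the following property. Let $u$ be a subsolution in $U=B_r(x_0)\times(t_0-\theta r^2,t_0)\subset Q$. If $u(x_0,t_0)\ge M>0$ and $u\le2M$ in $\overline U$, then
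\[
\int_{U\cap\{u\ge M/2\}}w_\theta\ge c_0r^{n+2}.
\]
\end{lemma}

\begin{proof}
The function $v=2-u/M$ is a nonnegative supersolution with $v(x_0,t_0)\le1$. Take $\alpha=16/r^2$, $\beta=\alpha/\theta$, and
\[
Z=\big\{(y,s):|y-x_0|\le r/8,\ \tfrac54\le\beta(t_0-s)\le\tfrac32\big\}.
\]
For $(y,s)\in Z$, the paraboloid $P^{\alpha,\beta}_{y,s}$ is negative on the parabolic boundary of $U$. It is at least $\frac98$ at $(x_0,t_0)$, and at most $\frac32$ in $\overline U$. So all touching points lie in $U\cap\{u\ge M/2\}$. Since $|Z|=c_0\theta r^{n+2}$, the claim follows from Lemma \ref{area}.
\end{proof}

\begin{lemma}\label{final}
Assume \eqref{H} with
\[
\ve:=\frac{1-\sigma-(n+1)\nu}{n+2}>0 .
\]
If $u\ge0$ is a solution in $Q$ with $u(0,0)\le1$, then $\sup_{Q^-}u\le\exp\big(CK^{1+\nu/\ve}\big)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The cylinder attached to each level.} Let $N_j$ be as in Lemma \ref{decay}, and put $k_j=N_j+5$. Let $I_j$ be the set of integers $k$ with $k_j\le k<k_{j+1}$. For $k\in I_j$ define $E_k$, $r_k$ and $h_k$ by
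\[
E_k=R_*\cap\{2^{k-1}\le u\le2^{k+1}\},\qquad c_0r_k^{n+2}=2\int_{E_k}w_{\theta_j},\qquad h_k=\theta_jr_k^2 .
\]
The sets $E_k$ with $k\in I_j$ lie in $R_*\cap\{u>12\cdot2^{N_j}\}$, and no point belongs to more than three of them. By Lemma \ref{decay} and \eqref{H},
\[
\sum_{k\in I_j}r_k^{n+2}\le CKm_j^{1-\sigma},\qquad\#I_j\le CKm_j^{-\nu}.
\]
H\"older's inequality gives
\begin{align*}
\sum_{k\in I_j}r_k&\le\big(CKm_j^{-\nu}\big)^{\frac{n+1}{n+2}}\big(CKm_j^{1-\sigma}\big)^{\frac1{n+2}}=CKm_j^{\ve},\\
\sum_{k\in I_j}h_k&\le m_j^{-\tau}\big(CKm_j^{-\nu}\big)^{\frac n{n+2}}\big(CKm_j^{1-\sigma}\big)^{\frac2{n+2}}=CKm_j^{2\ve+\sigma}\le CKm_j^{\ve}.
\end{align*}
We can therefore choose $J$ with $m_J\ge cK^{-1/\ve}$ and
\begin{equation}\label{sum}
\sum_{k\ge k_J}(r_k+h_k)\le\tfrac14 .
\end{equation}
For this $J$ we have $k_J\le CKm_J^{-\nu}\le CK^{1+\nu/\ve}$.

\medskip
\textbf{Step 2: The stack.} We claim that $u<2^{k_J}$ in $Q^-$. Suppose instead that $u(z_{k_J})\ge2^{k_J}$ for some $z_{k_J}\in Q^-$. We construct points $z_k=(x_k,t_k)$, $k\ge k_J$, such that
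\[
u(z_k)\ge2^k,\qquad z_{k+1}\in D_k:=\{|x-x_k|\le r_k,\ t_k-h_k\le t\le t_k\}.
\]
Assume that the points up to $z_k$ have been found. By \eqref{sum}, $D_k\subset R_*$.

If $r_k=0$, then $|E_k|=0$. By continuity $u(z_k)\ge2^{k+1}$, and we take $z_{k+1}=z_k$. If $r_k>0$ and $u\le2^{k+1}$ in $D_k$, then Lemma \ref{growth} with $M=2^k$ and $\theta=\theta_j$, where $k\in I_j$, gives
\[
c_0r_k^{n+2}\le\int_{E_k}w_{\theta_j}=\tfrac12c_0r_k^{n+2},
\]
which is impossible. So $D_k$ contains a point $z_{k+1}$ with $u(z_{k+1})>2^{k+1}$.

Thus $u$ is unbounded in $R_*$, contrary to $u\in C(\overline Q)$. This proves the claim and the lemma.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{lam}]
We apply Lemma \ref{final} to $u/(u(0,0)+\delta)$ and let $\delta\downarrow0$. Its hypothesis $\ve>0$ reads
\[
(n+2)\sigma+(n+1)\tau<1 .
\]
For the exponents of Lemma \ref{check}(i) this means $q>n+2$, and then $1+\nu/\ve=q/(q-n-2)$. For the exponents of Lemma \ref{check}(ii) it means $p>(n+2)(n-1)+1=n^2+n-1$.
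\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
We use Lemma \ref{decay} with $\nu=1/q$ and $K=\|w\|_{L^q(Q)}$. If $e^k<12\cdot2^{N_0}$, then $k\le CK$ and the estimate is trivial. Otherwise, choose $j$ with $12\cdot2^{N_j}\le e^k<12\cdot2^{N_{j+1}}$. Then $k\le CKm_j^{-1/q}$, and so
\[
|\{u>e^k\}\cap Q^-|\le m_j\le(CK/k)^q .\qedhere
\]
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{area}]
For a function $v$ put $M=I+D^2v/\alpha$ and $\zeta=1-v_t/\beta$. Let $\mathcal J(v)=\zeta\det M$ where $M\ge0$ and $\zeta\ge0$, and $\mathcal J(v)=0$ elsewhere. This is a continuous function of $(D^2v,v_t)$ with growth of order at most $n+1$.

Suppose first that $v$ is smooth, but not necessarily a supersolution. If $P^{\alpha,\beta}_{y,s}$ touches $v$ from below at an interior point, then $M\ge0$ and $\zeta\ge0$ there, and
\[
y=x+\frac{Dv}\alpha,\qquad s=t-\frac v\beta-\frac{|Dv|^2}{2\alpha\beta}.
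\]
For the map $(x,t)\mapsto(y,s)$ given by these formulas we have $ds=\zeta\,dt-\beta^{-1}Dv\cdot dy$. So its Jacobian is $\zeta\det M$. If every paraboloid of the family touches $v$ at a point of an open set $V\Subset U$, the area formula gives
\begin{equation}\label{ar}
|Z|\le\int_V\mathcal J(v).
\end{equation}

Now let $v$ be as in the lemma. The set $\cC$ is compact. Fix an open set $V$ with $\cC\subset V\Subset U$. Extend $v$ continuously and mollify it, to obtain smooth functions $v_i\to v$ uniformly on $\overline U$ and in $W^{2,1}_{n+1}(V)$. Since $Z$ is compact, for large $i$ every paraboloid of the family starts strictly below $v_i$ and later exceeds it. Hence it touches $v_i$ from below. As $i\to\infty$, such touching points can accumulate only on $\cC$, so they eventually lie in $V$. We apply \eqref{ar} to $v_i$, let $i\to\infty$, and then shrink $V$ to $\cC$. This gives $|Z|\le\int_\cC\mathcal J(v)$.

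It remains to bound $\mathcal J(v)$. Almost everywhere,
\[
a:M+\frac\zeta\theta=\tr a+\frac1\theta+\frac{a:D^2v-v_t}\alpha\le\tr a+\frac1\theta .
\]
Where $M\ge0$ and $\zeta\ge0$, we apply the inequality between the arithmetic and geometric means to $\zeta/\theta$ and the eigenvalues of $a^{1/2}Ma^{1/2}$. It gives
\[
\frac\zeta\theta\det a\det M\le\Big(\tr a+\frac1\theta\Big)^{n+1}.
\]
Hence $\mathcal J(v)\le\theta w_\theta$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Lemma \ref{barriers}]
Where $a=a[b,e]$, the chain rule for a function $F$ of $(X,Y,t)$ gives
\begin{equation}\label{chain}
\cL F=b:D_X^2F+\partial_{X_1}F+e:D_Y^2F-\sum_{i=1}^2(b:D^2G_i)\,\partial_{Y_i}F-\partial_tF .
\end{equation}
The only nonzero blocks of $D^2G_1$ and $D^2G_2$ are, respectively,
\[
e^{x_2}\begin{pmatrix}-\cos x_1&-\sin x_1\\-\sin x_1&\cos x_1\end{pmatrix},\qquad
e^{x_2}\begin{pmatrix}-\sin x_1&\cos x_1\\\cos x_1&\sin x_1\end{pmatrix}.
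\]
Thus $\tr D^2G_i=0$ and $D^2G_i:D^2G_l=2e^{2x_2}\delta_{il}$. It follows that $b:D^2G_i=Y_i/(4h)$ for $a_{\rm core}$, and $b:D^2G_i=0$ for $a_{\rm wall}$.

\medskip
(i) Put $\kappa=16\mu h=h^2/(4\log(1/h))$ and $g(Y)=1-he^{|Y|^2/\kappa}$. Then $g>0$ exactly when $|Y|<h/2$. On the set where $\underline u>0$ we have $\varrho<\frac12$, so $a=a_{\rm core}$ there. A direct computation gives
\[
\mu\Delta g-\frac{Y\cdot Dg}{4h}=\frac14e^{|Y|^2/\kappa}\Big(\frac{|Y|^2}\kappa-1\Big).
\]
The right side is nonnegative if $|Y|^2\ge\kappa$. If $|Y|^2\le\kappa$, it is at least $-\frac14$, while $g\ge\frac12$ for small $h$. In both cases it is at least $-g$.

Next put $d=\frac14-|X|^2$ and $f=d^2$. Since $\frac12I\le b\le2I$, for $|X|<\frac12$ we have
\[
b:D^2f+\partial_{X_1}f=8\,bX\cdot X-4d\,(\tr b+X_1)\ge4|X|^2-Cd\ge1-C'd\ge-C_1f .
\]
Here $C'=C+4$ and $C_1=(C')^2/4$ depend only on $n$. By \eqref{chain}, (i) holds with $\gamma=C_1+1$.

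\medskip
(ii) On $\{1\le\varrho\le2\}$ we have $a=a[I,e]$ with $\tr e\ge1$ and $eY\cdot Y\le h^4$. Using $n\ge4$ and $|X|^2\le2$, we find
\[
aD\varrho\cdot D\varrho=4|X|^2+\frac{4\,eY\cdot Y}{h^4}\le12,\qquad
\cL\varrho=2(n-2)+2X_1+\frac{2\tr e}{h^2}\ge\frac2{h^2}.
\]
Since $k=1/(6h^2)$, it follows that
\begin{equation}\label{wall}
\cL\psi=k\psi\,\big(k\,aD\varrho\cdot D\varrho-\cL\varrho\big)\le0 .
\end{equation}
On $\{2\le\varrho\le3\}$ we have $|D\varrho|\le C/h$ and $|D^2\varrho|+|\varrho_t|\le C/h^2$. Therefore $|\cL\psi|\le Ck^2h^{-2}e^{-k}\le Ch^{-6}e^{-k}$ there. For $\varrho\ge3$, $\psi$ vanishes. This proves (ii).

\medskip
Finally, consider the variant used for $n=2,3$. Part (i) follows from the computation for $f$, with $b=I$ and with $\frac12\partial_{X_1}$ in place of $\partial_{X_1}$. On $\{1\le\varrho\le2\}$,
\[
aD\varrho\cdot D\varrho\le4h^2,\qquad\cL\varrho=2\tr a+X_1\ge2-\sqrt2>\tfrac12 .
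\]
So \eqref{wall} holds with $k=1/(8h^2)$. The estimate on $\{\varrho\ge2\}$ is unchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} S. N. Armstrong and C. K. Smart, \emph{Regularity and stochastic homogenization of fully nonlinear equations without uniform ellipticity}, Ann. Probab. \textbf{42} (2014).

\bibitem{A} V. Arya, \emph{An intrinsic Harnack inequality for some non-homogeneous parabolic equations in non-divergence form}, arXiv:2105.07616.

\bibitem{AJ1} V. Arya and V. Julin, \emph{H\"older continuity and Harnack estimate for non-homogeneous parabolic equations}, arXiv:2405.03283.

\bibitem{AJ2} V. Arya and V. Julin, \emph{Harnack inequality for degenerate fully nonlinear parabolic equations}, arXiv:2506.10608.

\bibitem{BS} P. Bella and M. Sch\"affner, \emph{Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations}, Comm. Pure Appl. Math. \textbf{74} (2021).

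\bibitem{BC} N. Berger and D. Criens, \emph{A parabolic Harnack principle for balanced difference equations in random environments}, Arch. Ration. Mech. Anal. \textbf{245} (2022).

\bibitem{Bo} D. Bowman, \emph{Harnack inequality for non-uniformly elliptic equations in non-divergence form}, preprint.

\bibitem{CFP} S. Cho, J. Fang and T. Phan, \emph{Harnack inequality for singular or degenerate parabolic equations in non-divergence form}, preprint (2024).

\bibitem{DG} J.-D. Deuschel and X. Guo, \emph{Quenched local central limit theorem for random walks in a time-dependent balanced random environment}, Probab. Theory Related Fields \textbf{182} (2022).

\bibitem{IS} C. Imbert and L. Silvestre, \emph{An introduction to fully nonlinear parabolic equations}, in: An introduction to the K\"ahler--Ricci flow, Lecture Notes in Math. 2086, Springer, 2013.

\bibitem{KK} S. N. Kruzhkov and I. M. Kolodii, \emph{A priori estimates and Harnack's inequality for generalized solutions of degenerate quasilinear parabolic equations}, Siberian Math. J. \textbf{18} (1977).

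\bibitem{Kr} N. V. Krylov, \emph{Sequences of convex functions, and estimates of the maximum of the solution of a parabolic equation}, Siberian Math. J. \textbf{17} (1976).

\bibitem{KS} N. V. Krylov and M. V. Safonov, \emph{A certain property of solutions of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980).

\bibitem{Mo} C. Mooney, \emph{A proof of the Krylov--Safonov theorem without localization}, Comm. Partial Differential Equations \textbf{44} (2019).

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007).

\bibitem{Tr} N. S. Trudinger, \emph{On the regularity of generalized solutions of linear, non-uniformly elliptic equations}, Arch. Ration. Mech. Anal. \textbf{42} (1971).

\bibitem{Ts} K. Tso, \emph{On an Aleksandrov--Bakel'man type maximum principle for second-order parabolic equations}, Comm. Partial Differential Equations \textbf{10} (1985).

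\bibitem{Wa} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. \textbf{62} (2013).

\end{thebibliography}

\end{document}
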